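# Product replacement graphs of finite groups are connected with O(log log |G|) extra generators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all generating $k$-tuples of a finite group $G$ are Nielsen equivalent once $k\ge d(G)+C\log r$. Here $C$ is an absolute constant, and $r$ bounds the degrees of the alternating composition factors of $G$ and the ranks of those of Lie type. In particular, $k\ge d(G)+C\log\log|G|$ always suffices. For $A_n$ and $S_n$, $k\ge(4+o(1))\log_2 n$ suffices. It follows that the original product replacement algorithm produces a nearly uniform tuple in every finite group, from every starting tuple, in time nearly linear in $\log|G|$ when $d(G)$ is bounded. The proof uses fracture graphs and a metric analogue of them for linear groups.

## 1. Introduction

Logarithms are to base 2, and all implied constants are absolute. Let $G$ be a finite group and $d(G)$ its minimal number of generators.

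The *product replacement graph* $\Gamma_k(G)$ has as vertices the generating $k$-tuples of $G$. Its edges are the moves $g_i\mapsto g_ig_j^{\pm1}$ and $g_i\mapsto g_j^{\pm1}g_i$ for $i\neq j$. If permutations and inversions of entries are also allowed, one obtains *Nielsen equivalence*, whose classes are the orbits of $\mathrm{Aut}(F_k)$.

Wiegold's conjecture asserts that $\Gamma_k(G)$ is connected when $G$ is simple and $k\ge3$. Pak asked whether it is connected for every finite $G$ when $k>d(G)$. See [Pak, Lu2].

### Previous results

The best bounds known to us are the following.

* **Arbitrary groups.** $\Gamma_k(G)$ is connected if $k\ge d(G)+m(G)$, where $m(G)$ is the largest size of an independent generating set. It is also connected if $k$ exceeds the length of every subgroup chain, and hence if $k>\log|G|$. See [Lu2, §3].
* **Soluble groups.** Dunwoody [Du] proved that $k>d(G)$ suffices.
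* **Alternating and symmetric groups.** Whiston's theorem [Wh] that $m(S_n)=n-1$ and $m(A_n)=n-2$ gives a bound linear in $n$. The graph $\Gamma_3(A_n)$ is connected for $n\le 11$ [CP].
* **Groups of Lie type.** Gilman, Evans and Garion treated $\mathrm{PSL}_2(q)$ and the Suzuki groups; see [AG, §1]. Avni and Garion [AG] proved that $k\ge c(r)$ suffices in rank $r$, with $c(r)$ at least exponential in $r$. Harper's estimate of $m(G)$ [Ha] gives a bound polynomial in $r$ and in the number of prime divisors of the field degree.

### New results

For a nonabelian finite simple group $T$, let $r(T)$ be $n$ if $T=A_n$, the rank of the ambient algebraic group if $T$ is of Lie type, and $1$ otherwise. If several descriptions apply, take the smallest value. Let $r(G)$ be the maximum of $2$ and the numbers $r(T)$ over the nonabelian composition factors $T$ of $G$. Then $r(G)\le\log|G|$ whenever $|G|\ge4$.

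**Theorem A.** *There is an absolute constant $C$ such that, for every finite group $G$, the graph $\Gamma_k(G)$ is connected whenever*
$$k\ge d(G)+C\log r(G).$$
*In particular, if $|G|\ge 4$, it is connected whenever $k\ge d(G)+C\log\log|G|$.*

**Theorem B.** *Let $n\ge6$. If $2^{k-1}\ge(k+1)n^4$, then $\Gamma_k(A_n)$ and $\Gamma_k(S_n)$ are connected. This holds for all $k\ge5\log n+3$.*

We do not prove the conjectured threshold $d(G)+1$. Theorem A establishes it up to an additive term $O(\log r(G))$.

The *product replacement algorithm* [CLMNO] runs a random walk on $\Gamma_k(G)$. By [LuP, KKN], this walk mixes rapidly on the component of its starting point. That alone does not make the output uniform: the component might be small, and generating tuples can be strongly biased when $k$ is small [BP]. A modified algorithm, with an accumulator, was analysed in [MM]. Theorem A gives the following for the original algorithm.

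**Corollary C.** *There is an absolute constant $C'$ with the following property. Let $|G|\ge4$, $0<\varepsilon<1$ and*
$$k\ge d(G)+C'\log\log|G|+\log(1/\varepsilon).$$
*From any starting vertex, after $C'k^2\log|G|$ steps, the lazy random walk on $\Gamma_k(G)$ is within $\varepsilon$ of the uniform distribution on $G^k$ in total variation.*

### Method

Anzanello, Fernandes and Spiga [AFS], building on [CFLM], bound the size of certain independent generating sets of $A_n$ using *fracture graphs*. For each generator they choose an edge joining two orbits of the group generated by the other generators, and they count these edges.

We make the same count relative to a subgroup $H$. It shows that some generator is responsible for few fractures. Multiplying that generator by a random word in the others produces an element that nearly halves the number of $H$-orbits (§2).

For linear groups, we replace the number of orbits by a distance to a fixed-point set in a CAT(0) space, and the edge count by a Pythagorean inequality (§3). Sections 4 and 5 treat the groups of Lie type, and §6 treats arbitrary groups. We use the classification of finite simple groups.

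Avni and Gelander [AGe, §4] have announced related quantitative results on linear and compact variants of Wiegold's conjecture.

## 2. Systems and fracture graphs

For the reduction in §6, we work with tuples of subgroups.

**Definition.** Let $T$ be a finite group and $H\le T$. A *system* in $T$ with *base* $H$ and $s$ *slots* is a nonempty set $\mathcal R$ of $s$-tuples $Y=(Y_1,\dots,Y_s)$ of subgroups of $T$ with the two properties below. We write $K_i(Y)=\langle H,Y_j:j\ne i\rangle$.

* **(S1)** $\langle H,Y_1,\dots,Y_s\rangle=T$ for every $Y\in\mathcal R$.
* **(S2)** For every $Y\in\mathcal R$ and every $i$ there is $a\in T$ such that, for every $w\in K_i(Y)$, some $Y'\in\mathcal R$ has $aw\in Y_i'$ and $Y_j'=Y_j$ for all $j\ne i$.

The basic example has base $1$. It consists of the tuples $(\langle g_1\rangle,\dots,\langle g_k\rangle)$, where $(g_1,\dots,g_k)$ runs over a Nielsen class of generating tuples. In (S2) one takes $a=g_i$.

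To *freeze* a set $I$ of slots, choose $Y\in\mathcal R$, keep only the tuples that agree with $Y$ on $I$, and delete the coordinates in $I$. The result is a system with base $\langle H,Y_i:i\in I\rangle$ and $s-|I|$ slots. Successive freezings amount to a single freezing. By (S1) we always have the following move.

* **(M)** If $H\le P<T$, one can freeze one slot to obtain a base not contained in $P$.

Reaching a property *costs at most $c$* if, in every system under consideration with at least $c$ slots, one can freeze at most $c$ slots to obtain a base with that property. The costs of successive steps add.

Let $T$ act transitively on a finite set $\Omega$, on the left. For $K\le T$, let $o(K)$ be the number of $K$-orbits, and put $e(K)=o(K)-1$.

**Lemma 2.1 (fracture count).** *For every $Y\in\mathcal R$ we have $\sum_i e(K_i(Y))\le e(H)$.*

*Proof.* Form a multigraph on the $H$-orbits. For each $\omega\in\Omega$ and $y\in Y_i$, join the orbits of $\omega$ and $y\omega$ by an edge of colour $i$. By (S1) this graph is connected, so it has a spanning tree with $e(H)$ edges.

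Suppose that $c_i$ edges of the tree have colour $i$. Deleting them leaves $c_i+1$ components, each contained in one $K_i(Y)$-orbit. Hence $c_i\ge e(K_i(Y))$. Sum over $i$. ∎

**Proposition 2.2.** *In a system with $s$ slots, for any $t\le s$, one can freeze $t$ slots to obtain a base $H'$ with*
$$e(H')\le\frac{s+1}{s-t+1}\,2^{-t}\,e(H).$$

*Proof.* The factors telescope, so it suffices to treat $t=1$. Fix $Y\in\mathcal R$. By Lemma 2.1, some $K=K_i(Y)$ has $e(K)\le e(H)/s$. Take $a$ as in (S2), and let $g=aw$ with $w$ uniform in $K$.

If an $H$-orbit $O$ lies in the $K$-orbit $\bar O$, then
$$\Pr(gO=O)\le\mathbb E\,\frac{|gO\cap O|}{|O|}=\frac{|a\bar O\cap O|}{|\bar O|}.$$
The sum of the right side over the $H$-orbits $O\subseteq\bar O$ is at most $1$. So for some $w$, at most $o(K)$ of the $H$-orbits are $g$-invariant.

Every orbit of $\langle H,g\rangle$ is either one of these invariant orbits or a union of at least two $H$-orbits. Therefore $o(\langle H,g\rangle)\le(o(H)+o(K))/2$, and so
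$$e(\langle H,g\rangle)\le\frac{s+1}{2s}\,e(H).$$
Use (S2) to put $g$ in slot $i$, and freeze that slot. ∎

The finite 4-transitive groups are the symmetric groups, the alternating groups, and the Mathieu groups $M_n\le A_n$ for $n\in\{11,12,23,24\}$ [Ca].

We also use the following remark. The edges of $\Gamma_k(G)$ come from generators of a subgroup of index 2 in $\mathrm{Aut}(F_k)$, and inversion of the last entry represents the other coset. So *if all generating $k$-tuples are Nielsen equivalent to one fixed tuple with last entry $1$, then $\Gamma_k(G)$ is connected.*

**Proof of Theorem B.** Let $G$ be $A_n$ or $S_n$, acting on ordered 4-tuples of distinct points. Apply Proposition 2.2 to a Nielsen class, with $s=k$ and $t=k-3$. It gives
$$e(H')<(k+1)n^4/2^{k-1}\le1,$$
so $H'$ is 4-transitive.

If $H'\ne G$, apply (M), with $P=A_n$ if $G=S_n$ and with $P=H'$ if $G=A_n$. By the list of 4-transitive groups, the new base is $G$. Thus the class contains a tuple in which $k-2$ entries generate $G$.

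Replace the other two entries by a fixed generating pair $y_1,y_2$. Then replace the remaining entries by $1$. Hence every class contains $(y_1,y_2,1,\dots,1)$.

The last assertion holds because $2^{k-1}/(k+1)$ increases with $k$ and $4n\ge5\log n+4$. ∎

Now take $t=\lceil4\log n\rceil+1$ and $s\ge2t$ in Proposition 2.2. The same action gives:

**Corollary 2.3.** *For systems in $A_n$ with $n\ge25$, reaching the base $A_n$ costs $O(\log n)$.*

## 3. A fracture argument for linear groups

Let $\mathbb F$ be an algebraically closed field of any characteristic. Let $V$ be an irreducible $\mathbb FT$-module of dimension $n\ge2$, and put $M=\mathrm{End}(V)$ and $N=n^2$. By Burnside's theorem, $M$ is irreducible under the action $(g,h)A=gAh^{-1}$ of $T\times T$.

A *filtration* of $M$ is a function $x:M\setminus\{0\}\to\mathbb R$ such that every set $\{0\}\cup\{v:x(v)\ge\alpha\}$ is a subspace. A basis *splits* $x$ if each of these subspaces is spanned by basis vectors. Any two filtrations $x,y$ have a common splitting basis $(v_i)$, and
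$$d(x,y)^2=\sum_i\big(x(v_i)-y(v_i)\big)^2$$
does not depend on its choice.

The resulting metric space $\mathcal X$ is the product of $\mathbb R$ with the Euclidean cone over the spherical building of $\mathrm{SL}(M)$. It is therefore a complete CAT(0) space [BH, II.3.14, II.10A.4], and $\mathrm{GL}(M)$ acts on it by isometries. We use two standard facts [BH, Chapter II.2].

1. A finite group of isometries fixes the circumcentre of each of its orbits. Its fixed set is closed and convex.
2. If $x'$ is the point of a nonempty closed convex set $Z$ nearest to $x$, then $d(x,z)^2\ge d(x,x')^2+d(x',z)^2$ for all $z\in Z$.

For $K\le T$, let $\mathrm{Fix}(K)$ be the fixed set of $K\times K$ in $\mathcal X$. Note that $\mathrm{Fix}(T)$ consists of the constant filtrations. Put
$$\rho_K(x)=d(x,\mathrm{Fix}(K)),\qquad \delta_x(g)=\max\{d(x,(g,1)x),\ d(x,(1,g)x)\}.$$
Then $\delta_x(g^{-1})=\delta_x(g)$ and $\delta_x(gh)\le\delta_x(g)+\delta_x(h)$. Moreover,
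$$\tfrac12\max_{g\in K}\delta_x(g)\ \le\ \rho_K(x)\ \le\ 2\max_{g\in K}\delta_x(g).\tag{3.1}$$
The left inequality follows from the triangle inequality. For the right one, the $K\times K$-orbit of $x$ lies in the ball of radius $2\max_K\delta_x$ about $x$. Its circumcentre is therefore within that distance of $x$.

The next lemma starts from a trivial bound and doubles it repeatedly.

**Lemma 3.1.** *For $j\ge0$ put $\kappa_j=\min\{2^{j-1}n^{-3},\,1/16\}$. Let $\mathcal R$ be a system with base $H$ and more than $1024j$ slots, and let $x\in\mathrm{Fix}(H)$. Then there are $Y\in\mathcal R$ and $i$ with*
$$\rho_{Y_i}(x)\ge\kappa_j\,\rho_T(x).$$

*Proof.* We use induction on $j$, for all systems and all $x$ at once. Put $R=\rho_T(x)$. We may assume $R>0$.

*The case $j=0$.* Let $\gamma$ be the largest gap between consecutive values of $x$. Since $x$ takes at most $N$ values, $R\le\sqrt N\cdot N\gamma=n^3\gamma$.

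Let $U$ be the subspace on which $x$ lies above this gap. It is proper and nonzero, so $\{g\in T:gU=U=Ug\}$ is a proper subgroup of $T$ containing $H$. By (S1), some $g$ in some $Y_i$ lies outside this subgroup.

Thus one of the two translates of $x$ by $g$ has a different subspace above the gap. In a common splitting basis, some vector then lies above the gap for one filtration and below it for the other. So $\delta_x(g)\ge\gamma$, and (3.1) gives $\rho_{Y_i}(x)\ge R/(2n^3)$.

*From $j$ to $j+1$.* Suppose there are more than $1024(j+1)$ slots. Put $H_0=H$ and $x_0=x$. For $u=1,\dots,1024$, do the following.

* Apply the induction hypothesis to the current system, whose base is $H_{u-1}$, and to the point $x_{u-1}$.
* Freeze the slot obtained, and call the new base $H_u$.
* Let $x_u$ be the point of $\mathrm{Fix}(H_u)$ nearest to the original point $x$.

Put $D_u=d(x,x_u)$, so that $0=D_0\le D_1\le\dots\le R$. The point $x_u$ is fixed by the subgroup in the slot just frozen. Hence
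$$d(x_{u-1},x_u)\ge\kappa_j\,\rho_T(x_{u-1})\ge\kappa_j(R-D_{u-1}).$$
Since $x_u\in\mathrm{Fix}(H_{u-1})$, fact 2 gives
$$D_u^2\ge D_{u-1}^2+\kappa_j^2(R-D_{u-1})^2.$$
Write $D=D_{1024}$. Either $D\ge R/2$, or $D^2\ge1024\,\kappa_j^2R^2/4$. In both cases
$$D\ge\min\{1/2,\,16\kappa_j\}\,R=8\kappa_{j+1}R.$$

By (3.1), some $w\in H_{1024}$ has $\delta_x(w)\ge D/2$. At least one slot $i$ is still unfrozen. Take $a$ as in (S2) for this slot. Since $\delta_x(w)\le\delta_x(a)+\delta_x(aw)$, one of $a$ and $aw$ has $\delta_x\ge D/4$.

By (S2), that element lies in $Y_i$ for some tuple $Y$. Then (3.1) gives $\rho_{Y_i}(x)\ge D/8\ge\kappa_{j+1}R$. With its frozen coordinates restored, $Y$ belongs to $\mathcal R$. ∎

The conclusion of Lemma 3.1 concerns a single slot of the original system. The slots frozen during its proof can therefore be used again.

**Proposition 3.2.** *Reaching a base that is irreducible on $V$ costs $O(\log n)$.*

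*Proof.* Put $j=\lceil3\log n\rceil$, so that $\kappa_j=1/16$. Suppose more than $1024j$ slots remain. Let $W\subseteq M$ be the linear span of the image of $H$, and let $m=\dim W$.

Let $x$ equal $1$ on $W\setminus\{0\}$ and $0$ outside $W$. Then $x\in\mathrm{Fix}(H)$, and
$$\rho_T(x)^2=\min_{c\in\mathbb R}\big(m(1-c)^2+(N-m)c^2\big)=m(N-m)/N.$$
By Lemma 3.1 and (3.1), some slot of some tuple contains an element $g$ with $\delta_x(g)\ge\rho_T(x)/32$. We have $\delta_x(g)^2=2(\dim(W+W')-m)$, where $W'$ is $gW$ or $Wg^{-1}$. Freezing this slot therefore increases $m$ by at least
$$\frac{m(N-m)}{2048\,N}.$$

While $m\le N/2$, each such step multiplies $m$ by at least $1+2^{-12}$. Afterwards, each step multiplies $N-m$ by at most $1-2^{-12}$. So $m=N$ after $O(\log n)$ steps. ∎

**Corollary 3.3.** *Let $E$ be an $\mathbb FT$-module of dimension $m\ge2$ and composition length at most $8$. Reaching a base with the same linear span as $T$ in $\mathrm{End}(E)$ costs $O(\log m)$.*

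*Proof.* By Proposition 3.2 we may assume that $H$ is irreducible on each composition factor of $E$. Then $\mathrm{End}(E)$ has length at most $64$ as an $H\times H$-module. The span of any overgroup of $H$ is a submodule.

The elements of $T$ whose images lie in the span of the current base form a subgroup. As long as this subgroup is proper, (M) enlarges the span. This can happen at most $64$ times. ∎

## 4. Subfield subgroups and bounded rank

Let $\mathbf G$ be a simple adjoint algebraic group over $\overline{\mathbb F}_p$. For a Steinberg endomorphism $\tau$ of $\mathbf G$, put $L(\tau)=O^{p'}(\mathbf G^\tau)$. In this section $T=L(\sigma)$ is a simple group.

We use the following theorem of Burgoyne, Griess and Lyons [BGL, Theorem 1].

> There is an absolute constant $c_0$ such that, if $|L(\tau)|>c_0$, then $L(\tau)$ is simple, and every finite subgroup $K$ of $\mathbf G$ containing $L(\tau)$ satisfies $L(\tau^e)\le K\le\mathbf G^{\tau^e}$ for some integer $e\ge1$.

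Say that $H\le T$ has *full type* if it contains some $L(\tau)$ of order greater than $c_0$. The next lemma follows the field-enlarging strategy of Evans and of Avni and Garion [AG], using a covering argument.

**Lemma 4.1.** *If the base has full type, then reaching the base $T$ costs at most $3$.*

*Proof.* Let $L(\tau)\le H$ be as in the definition. Call the integer $e$ in the quoted theorem the *level* of $K$. It is determined by $|K|_p=b^e$, where $b=|L(\tau)|_p\ge4$.

Applying the theorem to $\tau^e$ shows that the level of $K$ divides the level of every finite overgroup of $K$. If $T$ has level $f$, then $T=L(\tau^f)$. So $T$ is its only subgroup of level $f$.

Choose $Y\in\mathcal R$ and $i$ so that the level $e$ of $\langle H,Y_i\rangle$ is maximal. We show that $e=f$.

Suppose $e<f$. By (S1), some $Y_j$ is not contained in $\mathbf G^{\tau^e}$. So $K=\langle H,Y_i,Y_j\rangle$ has level $e'>e$.

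For each prime $\pi$ dividing $e'$, let $\pi^c$ be the exact power of $\pi$ dividing $e'$. Let $f_\pi$ be the largest divisor of $f$ not divisible by $\pi^c$, and put
$$T_\pi=T\cap\mathbf G^{\tau^{f_\pi}}.$$
The level of $K\cap T_\pi$ divides $\gcd(e',f_\pi)=e'/\pi$. Hence
$$|K:K\cap T_\pi|\ge b^{\,e'-e'/\pi}\ge4^{\pi-1}.$$
Since $\sum_\pi4^{1-\pi}<1$, the subgroups $T_\pi$ do not cover any coset $aK$.

Apply (S2) to a third slot. We can put into it an element $g$ lying in no $T_\pi$. The level of $\langle H,g\rangle$ divides $f$ and divides no $f_\pi$. It is therefore a multiple of $e'$, contradicting the maximality of $e$. ∎

**Lemma 4.2.** *If $\mathbf G$ has rank at most $r_0$, then the cost of reaching the base $T$ is bounded in terms of $r_0$.*

*Proof.* As in [AG], we use the results of Larsen and Pink [LP, Theorem 0.6 and Proposition 3.5]. They provide a rational $\mathbf G$-module $E$, of dimension bounded in terms of $r_0$, with the following two properties.

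* If a finite subgroup $H$ has the same invariant subspaces in $E$ as $\mathbf G$, then $(\mathbf G^\tau)'\le H\le\mathbf G^\tau$ for some Steinberg endomorphism $\tau$.
* If $|T|$ is large in terms of $r_0$, then $T$ has the same invariant subspaces in $E$ as $\mathbf G$.

If $|T|$ is bounded, apply (M) at most $\log|T|$ times.

Otherwise, at most $(\dim E)^2$ applications of (M) give a base $H$ with the same span as $T$ in $\mathrm{End}(E)$. Boundedly many further applications make $|H|$ exceed any prescribed constant. Then $H$ has full type, and Lemma 4.1 applies. ∎

## 5. Classical groups of large dimension

Throughout this section, $n$ exceeds a sufficiently large absolute constant. Let $\tilde T$ be one of $\mathrm{SL}_n(q)$, $\mathrm{SU}_n(q)$, $\mathrm{Sp}_n(q)$ or $\Omega_n^\epsilon(q)$. In the orthogonal case we assume that $q$ is odd if $n$ is odd.

Let $V$ be the natural module over $\mathbb F=\overline{\mathbb F}_p$, and let $T\le\mathrm{PGL}(V)$ be the simple image of $\tilde T$. In this section, groups act on $\mathrm{End}(V)$ by conjugation.

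**Lemma 5.1.** *The $\tilde T$-module $\mathrm{End}(V)$ has length at most $7$. Every submodule containing a nonscalar element has dimension at least $n^2/10$.*

*Proof.* The composition factors are well known [KL, §5.4]. They consist of:

* one or two factors of dimension at least $\binom n2-2$;
* at most four trivial factors;
* one Frobenius twist of $V$, only when $p=2$ and $\tilde T$ is symplectic or orthogonal.

The perfect group $\tilde T$ acts trivially on a submodule with only trivial factors, so such a submodule consists of scalars. It remains to treat the symplectic and orthogonal groups with $p=2$.

Let $\beta$ be the invariant alternating form, and let $A$ be a nonscalar element of a submodule $U$. Call a nonzero $\mathbb F_q$-rational vector *singular* if it spans a totally singular subspace.

Suppose that $\beta(u,Av)=0$ for all orthogonal singular vectors $u,v$. The singular vectors in $v^\perp$ span $v^\perp$, so every singular $v$ is an eigenvector of $A$. Considering $u+v$ shows that orthogonal singular vectors have equal eigenvalues. Any two singular vectors are orthogonal to a third, so $A$ is scalar, a contradiction.

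Hence $\beta(\cdot,A\,\cdot)$ is nonzero on some rational maximal totally singular subspace $E$, of dimension $m\ge n/2-1$. The stabiliser of $E$ induces at least $\mathrm{SL}_m(q)$ on $E$. Restriction therefore maps $U$ onto a nonzero $\mathrm{SL}_m(q)$-submodule of $E^*\otimes E^*$.

In a rational basis $(e_i)$ of $E^*$, take a tensor in this submodule whose coefficient $b_{ij}$ of $e_i\otimes e_j$ is nonzero. For $a<c$ outside $\{i,j\}$, consider the elementary transvections
$$t:e_i\mapsto e_i+e_a,\qquad t':e_j\mapsto e_j+e_c.$$
The operator $(t'-1)(t-1)$ sends our tensor to $b_{ij}\,e_a\otimes e_c+b_{ji}\,e_c\otimes e_a$. These tensors are linearly independent. So $\dim U\ge\binom{m-2}2\ge n^2/10$. ∎

A system in $T$ lifts to a system in $\tilde T$ by taking full preimages. Apply Corollary 3.3 to $V\oplus\mathrm{End}(V)$. At cost $O(\log n)$, we reach a base such that every subgroup $K$ of $T$ containing it satisfies:

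> **(∗)** $K$ is irreducible on $V$, and every $K$-invariant subspace of $\mathrm{End}(V)$ containing a nonscalar element has dimension at least $n^2/10$.

**Lemma 5.2.** *A finite subgroup $K\le\mathrm{PGL}(V)$ satisfying (∗) has a unique minimal normal subgroup $S=S(K)$. If $S$ is nonabelian, then $K\le\mathrm{Aut}(S)$. One of the following holds.*

* **(a)** *$S$ is elementary abelian of order $n^2$, or is simple of Lie type in characteristic other than $p$.*
* **(b)** *$S$ is $A_{n+1}$ or $A_{n+2}$.*
* **(c)** *$S$ is the image of a quasisimple classical group in characteristic $p$ with natural module $V$.*

*In case (a), we have $\sqrt{\log|K|}=O(\log n)$. Also in case (a), there is an absolute $c>0$ such that every $K_0\le K$ satisfying (∗) with $S(K_0)\ne S$ has*
$$\log|K:K_0|\ge c\sqrt{\log|K|}.\tag{5.1}$$

*Proof.* Let $S$ be any minimal normal subgroup of $K$.

*Step 1: $S$ is irreducible and unique.* The preimage of $S$ in $\mathrm{GL}(V)$ spans a $K$-invariant algebra $B$, which is semisimple by Clifford's theorem. The centre of $B$ has dimension at most $n$, so it is scalar by (∗). Thus $V=V_1\otimes V_2$ and $B=\mathrm{End}(V_1)\otimes1$.

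Either $B$ or its commutant has dimension at most $n$. Both are $K$-invariant and $B$ is nonscalar, so (∗) gives $B=\mathrm{End}(V)$. In particular, $S$ is irreducible and $|S|\ge n^2$.

By Schur's lemma, taking commutators embeds the centraliser of $S$ in $\mathrm{PGL}(V)$ into $\mathrm{Hom}(S,\mathbb F^\times)$. This centraliser is therefore $S$ if $S$ is abelian, and trivial otherwise. Uniqueness follows.

*Step 2: $S$ abelian.* Lifts of distinct elements of $S$ are eigenvectors for $S$ in $\mathrm{End}(V)$, with distinct characters. They are linearly independent, so $|S|=n^2$. Hence
$$\log|K|\le\log(|S|\,|\mathrm{Aut}\,S|)=O(\log^2n).$$

Let $K_0$ be as in the statement. If $K_0\cap S$ were nontrivial, it would contain $S(K_0)$. That group would then be abelian of order $n^2$, and hence equal to $S$. So $K_0\cap S=1$ and $|K:K_0|\ge n^2$, which gives (5.1).

*Step 3: otherwise $S$ is simple.* Write $S=S_1\times\dots\times S_t$ with the $S_i$ nonabelian simple. Then $V=V_1\otimes\dots\otimes V_t$, with factors of a common dimension $a\ge2$. If $t\ge2$, the $K$-invariant subspace $\sum_i\mathrm{End}(V_i)$ has dimension at most $ta^2\le2n$. This contradicts (∗).

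So $S$ is simple. Since $|S|\ge n^2$, we may exclude any fixed finite list of simple groups. In particular, $S$ is alternating or of Lie type, and has no exceptional Schur multiplier.

*Step 4: $S=A_m$.* The lifts of the 3-cycles span a $K$-invariant subspace of dimension at most $m^3/3$. So $n\le2m^{3/2}$ by (∗).

For large $m$, the only nontrivial irreducible projective representation of $A_m$ of degree below $m^2/5$ is the fully deleted permutation module, of degree $m-1$ or $m-2$ [Ja, Wa]. This gives (b).

*Step 5: $S$ of Lie type in characteristic other than $p$.* Let $S$ have rank $\ell$ and field size $u$. Then $\log|K|\le\log|\mathrm{Aut}\,S|=O(\ell^2\log u)$, so $\sqrt{\log|K|}=O(\ell\log u)$.

By Landazuri and Seitz [LS], every nontrivial projective representation of $S$ outside its defining characteristic has degree at least $u^{c'\ell}$, for an absolute $c'>0$. Hence $n\ge u^{c'\ell}$. Using complex permutation representations, the same lower bound holds for the index of every proper subgroup of $S$.

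If $S(K_0)\ne S$, then $K_0$ does not contain $S$. So $|K:K_0|\ge|S:S\cap K_0|\ge u^{c'\ell}$. Both estimates for case (a) follow.

*Step 6: $S$ of Lie type in characteristic $p$.* Let $S$ have field size $p^f$. Let $\mathbf X$ be the corresponding simply connected algebraic group, of rank $\ell$.

By Steinberg's theorems [St], $V$ extends to an irreducible $\mathbf X$-module
$$V=\bigotimes_{i=0}^{f-1}V_i^{[i]}.$$
Here $[i]$ denotes the $i$-th Frobenius twist, and the $V_i$ are uniquely determined restricted modules, with the usual additional restriction for Suzuki and Ree groups. The set $I=\{i\in\mathbb Z/f:V_i\text{ is nontrivial}\}$ is nonempty and has at most $\log n$ elements.

Let $K_1\trianglelefteq K$ consist of the elements inducing inner-diagonal automorphisms of $S$. These automorphisms are induced by elements of $\mathbf X$, and $S$ has trivial centraliser. So $K_1$ lies in the image of $\mathbf X$ in $\mathrm{PGL}(V)$.

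In $\mathrm{Aut}(S)/\mathrm{Inndiag}(S)$, the Frobenius automorphism generates a subgroup of index at most $6$ and of order $f$, $2f$ or $3f$. Its $j$-th power translates $I$ by $j$. The group $K$ preserves the isomorphism class of $V$, and at most $|I|$ translations preserve $I$. Hence
$$|K:K_1|\le18\log n.$$

The Lie algebra of the image of $\mathbf X$ in $\mathrm{GL}(V)$ is a nonscalar $K_1$-invariant subspace of dimension $\dim\mathbf X$. Applying (∗) to the sum of its $K$-conjugates gives
$$\dim\mathbf X\ge\frac{n^2}{180\log n}.$$
So $\mathbf X$ is classical, $\ell$ is large, and $n<\ell^2/2$. For large $\ell$, every nontrivial irreducible $\mathbf X$-module of dimension below $\ell^2/2$ is a twist of the natural module or of its dual [KL, §5.4]. This gives (c). ∎

**Proposition 5.3.** *Reaching the base $T$ costs $O(\log n)$.*

*Proof.* We may assume that the base and all its overgroups in $T$ satisfy (∗).

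*Reaching case (c).* While the base $K$ is of type (a) or (b), apply (M) to the proper subgroup $N_T(S(K))$. This gives a strictly increasing chain of bases in which consecutive members have different minimal normal subgroups.

At most four members have type (b), since there are only four possible orders. If $K$ has type (a) and $K_0$ is its predecessor, then (5.1) gives
$$\sqrt{\log|K|}-\sqrt{\log|K_0|}\ \ge\ \frac{\log|K:K_0|}{2\sqrt{\log|K|}}\ \ge\ \frac c2.$$
Since $\sqrt{\log|K|}=O(\log n)$ in type (a), there are $O(\log n)$ members of that type.

We therefore reach a base $K$ of type (c). Its order is at least $2^{n^2/5}$, so all its overgroups in $T$ also have type (c).

*Matching the forms.* Let $Q\le\tilde T$ be the quasisimple classical group with image $S(K)$. Suppose that $Q$ fixes a nonzero bilinear or quadratic form on $V$ that $\tilde T$ does not fix.

Since $Q$ is irreducible, its invariant form of that kind is unique up to scalars. So $K$ stabilises the line spanned by the form. The perfect group $\tilde T$ does not stabilise this line. By (M), we can pass to a base $K'$ that does not stabilise it either.

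The classical group $Q'$ attached to $K'$ contains $Q$, because $K'/S(K')$ is soluble. It fixes no nonzero form of the given kind: such a form would span the same line, and $K'$ would stabilise that line.

After at most two such steps, $Q$ and $\tilde T$ fix the same bilinear and quadratic forms. The ambient algebraic group of each is the identity component of the stabiliser of these forms in $\mathrm{SL}(V)$. So the two ambient groups coincide, and the base has full type. Apply Lemma 4.1. ∎

We can now treat all simple groups.

**Theorem 5.4.** *There is an absolute constant $C_1\ge1$ with the following property. Let $T$ be a nonabelian finite simple group, and let $r\ge\max\{2,r(T)\}$. Every system in $T$ with trivial base and at least $C_1\log r$ slots contains a tuple in which at most $C_1\log r$ entries generate $T$.*

*Proof.* Large alternating groups are covered by Corollary 2.3. Classical groups of large dimension are covered by Proposition 5.3, and the other groups of Lie type by Lemma 4.2. For the finitely many remaining groups, apply (M) at most $\log|T|$ times. ∎

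## 6. Arbitrary finite groups

Fix $r\ge2$, put $t=\lceil C_1\log r\rceil$, and let $s\ge t+3$. By the remark preceding the proof of Theorem B, Theorem A follows from the next proposition.

**Proposition 6.1.** *Let $r(G)\le r$ and $G=\langle y_1,\dots,y_d\rangle$. Every generating $(d+s)$-tuple of $G$ is Nielsen equivalent to $(y_1,\dots,y_d,1,\dots,1)$.*

*Proof.* We use induction on $|G|$, as in Dunwoody's proof for soluble groups. The trivial group is clear. Let $N$ be a minimal normal subgroup of $G$. By induction applied to $G/N$, we may assume that the tuple is
$$(h_1,\dots,h_d,n_1,\dots,n_s),\qquad h_i\in y_iN,\quad n_j\in N.$$
Put $H=\langle h_1,\dots,h_d\rangle$, so that $HN=G$.

*Step 1: it suffices to arrange that $H$ and some $s-2$ of the $n_j$ generate $G$.*

Choose $z_1,z_2$ generating a simple direct factor of $N$. This is possible because finite simple groups are 2-generated. By the minimality of $N$, we have $\langle H',z_1,z_2\rangle=G$ for every subgroup $H'$ with $H'N=G$.

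Replace the two superfluous entries by $z_1$ and $z_2$. A third entry among the $n_j$ can now be replaced by any element of $G$. Set it equal to $h_1^{-1}y_1$, and use it to change $h_1$ into $y_1$.

The first $d$ entries still generate a supplement to $N$, so we can repeat this for $h_2,\dots,h_d$. Finally, replace the last $s$ entries by $1$.

The condition of Step 1 already holds if all $n_j$ are trivial. It also holds if $N$ is abelian, since then $H$ and any nontrivial $n_j$ generate $G$. So assume that $N=T^m$ with $T$ nonabelian simple, and that some $n_j\ne1$. Let $\pi_1,\dots,\pi_m$ be the coordinate projections. The group $H$ permutes the factors transitively.

*Step 2: reaching a subdirect subgroup.*

For $x\in N$, let $[x]$ be the subgroup generated by the $H$-conjugates of $x$. The subgroup $\langle[n_1],\dots,[n_s]\rangle$ is nontrivial and normal in $G$, so it equals $N$. Consider the moves
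$$n_i\mapsto n_iw,\qquad w\in\langle[n_j]:j\ne i\rangle.\tag{6.1}$$
They are products of Nielsen moves, and they preserve the subgroup generated by all the $[n_j]$.

Let $(n_j)$ run over all tuples reachable by these moves. The tuples $(\pi_1[n_1],\dots,\pi_1[n_s])$ form a system in $T$ with trivial base. In (S2) one takes $a=\pi_1(n_i)$.

By Theorem 5.4, after applying moves and renumbering, the subgroup
$$D=\langle[n_1],\dots,[n_t]\rangle$$
satisfies $\pi_1(D)=T$. Since $D$ is $H$-invariant, it is subdirect in $T^m$.

*Step 3: one further entry suffices.*

By Scott's lemma [Sc], a subdirect subgroup $K$ of $T^m$ is the direct product of full diagonal subgroups over the blocks of a partition of $\{1,\dots,m\}$. Let $b(K)$ be the number of blocks, so that $|K|=|T|^{b(K)}$.

Suppose that $K'<K$ are both subdirect and $H$-invariant. Each block of $K'$ is a union of blocks of $K$, and $H$ permutes each set of blocks transitively. Thus $b(K')\le b(K)/2$, and
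$$|K:K'|\ge60^{\,b(K)/2}.\tag{6.2}$$

Now keep $n_1,\dots,n_t$ fixed, and allow the moves (6.1) in the other slots. Choose a reachable tuple and an index $i>t$ maximising $b(\langle D,[n_i]\rangle)$. We claim that $\langle D,[n_i]\rangle=N$.

Suppose not. Then for some $j>t$, the group $K=\langle D,[n_i],[n_j]\rangle$ is strictly larger. Put $b=b(K)$, and choose one coordinate from each block of $K$.

Suppose that two chosen coordinates $\alpha,\beta$ lie in the same block of $D$. Then $\pi_\beta=\varphi\pi_\alpha$ on $D$, for a unique $\varphi\in\mathrm{Aut}(T)$. Let $L_{\alpha\beta}$ be the intersection of the $H$-conjugates of the subgroup
$$\{x\in N:\pi_\beta(x)=\varphi\pi_\alpha(x)\}.$$
The group $L_{\alpha\beta}$ contains $D$ but does not contain $K$. By (6.2),
$$|K:K\cap L_{\alpha\beta}|\ge60^{b/2}>\binom b2.$$

There are at most $\binom b2$ subgroups $L_{\alpha\beta}$, so they cover no coset of $K$. Take a third index $l>t$, and an element $x\in n_lK$ lying in no $L_{\alpha\beta}$. The move $n_l\mapsto x$ is of the form (6.1).

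The chosen coordinates lie in distinct blocks of $\langle D,[x]\rangle$. Indeed, if $\alpha$ and $\beta$ shared a block, then this $H$-invariant overgroup of $D$ would lie in $L_{\alpha\beta}$. So $b(\langle D,[x]\rangle)\ge b$, contradicting maximality.

This proves the claim. Hence $H$ and $t+1\le s-2$ of the $n_j$ generate $G$, and Step 1 applies. ∎

**Proof of Corollary C.** Take $C'$ large. By Theorem A, $\Gamma_k(G)$ is connected.

Kaluba, Kielak and Nowak [KKN] proved that, for large $k$, the Laplacian of $\mathrm{SAut}(F_k)$ with respect to the $4k(k-1)$ product replacement moves has spectral gap at least $ck$, with $c>0$ absolute. So the lazy walk on $\Gamma_k(G)$ has spectral gap at least $c/(8k)$.

After $u$ steps, its total variation distance from the uniform distribution on generating tuples is therefore at most
$$|G|^{k/2}\exp(-cu/(8k)).$$
Since $k\ge\log(1/\varepsilon)$, this is at most $\varepsilon/2$ when $u\ge C'k^2\log|G|$.

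Lubotzky [Lu1] proved that $G$ has at most $(\log|G|)^2\,j^{d(G)+2}$ maximal subgroups of index $j$. So the proportion of $k$-tuples that do not generate $G$ is at most
$$(\log|G|)^2\sum_{j\ge2}j^{d(G)+2-k}\ \le\ 3(\log|G|)^2\,2^{d(G)+2-k}\ \le\ \varepsilon/2.$$
Adding the two errors proves the corollary. ∎
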